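# Decentralized non-convex optimization is no easier in fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$ nodes that seek a stationary point of the average of their smooth non-convex costs on $\mathbb R^p$. The known tight lower bounds for this problem need a dimension that grows with the accuracy, and those for communication also restrict the form of the algorithm. We remove both restrictions. Let $T=L\Delta/\epsilon$ be the iteration bound of gradient descent. In every dimension $p\ge100$, any randomized protocol, with arbitrary messages and unlimited local computation, must send $\Omega(pT\max\{1,\sqrt{n/\log T}\})$ bits, while $O(pT\sqrt n)$ bits suffice. In every dimension $p\ge12$, the component gradient complexity of a sum of $N$ costs is $\Theta(\sqrt N\,T)$. Both results concern high accuracy, $T\gtrsim\sqrt n$ and $T\gtrsim\sqrt N$ respectively. In particular, gradient descent is optimal up to a constant factor already in dimension twelve.

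## I. Introduction

Consider $n$ nodes, each holding $m$ smooth non-convex costs, that cooperate on
$$
\min_{x\in\mathbb R^p}F(x):=\frac1n\sum_{i=1}^nf_i(x),\qquad f_i:=\frac1m\sum_{j=1}^mf_{i,j}.\tag{1}
$$
A point $x$ is *$\epsilon$-accurate* if $\|\nabla F(x)\|^2\le\epsilon$. With $L$ the smoothness parameter and $\Delta$ the initial gap, we write $T:=L\Delta/\epsilon$ and $N:=nm$.

GT-SAGA, analyzed by Xin, Khan and Kar [1], and its successors take a number of iterations proportional to $T$. The lower bounds that support this rate spend a new coordinate on each step of progress, so they need $p\to\infty$ as $\epsilon\to0$. In an application, however, $p$ is fixed; it ranges from 51 to 478 in the classification experiments of [1]. For convex costs this regime is exponentially easier, because cutting planes apply. Moreover, a node knows its own cost completely and need not transmit gradients at all. We determine what Problem (1) costs when the dimension is fixed and the algorithm is arbitrary.

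### A. Related work

Recursive variance reduction [3], [4] uses $O(N+\sqrt N\,T)$ component gradients. It has decentralized [2] and compressed [5] versions. Carmon et al. [7] proved the lower bound $\Omega(T)$ for one function. Peng, Tang and Jia [8] recently proved $\Omega(N+\sqrt N\,T)$ for individually smooth components. Both constructions have a dimension that grows with $T$. The same is true of the network lower bounds [9], [10], which also restrict how the iterates are formed from gradients.

Tsitsiklis and Luo [11] initiated the study of unrestricted protocols. For two convex costs in fixed dimension, they showed that polylogarithmically many bits in $1/\epsilon$ suffice. Alistarh and Korhonen [13] proved unconditional bounds of order $np\log(1/\epsilon)$ for quadratics. Arjevani and Shamir [12] asked for multi-round lower bounds without structural assumptions.

The fixed-dimensional problem goes back to Vavasis [14]. On the unit cube, gradient descent can be beaten in every fixed dimension [14], [15]. On $\mathbb R^2$, Hollender and Zampetakis [16] showed that the complexity is $\Theta(\sqrt T)$. To our knowledge, no lower bound above $\sqrt T$ was known in any fixed dimension.

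### B. Our contributions

*1) Communication.* We determine the bit complexity of (1) in every dimension $p\ge100$, with no relation between $p$ and either $n$ or $\epsilon$. The bounds match up to a constant for bounded $n$, and up to $\sqrt{\log T}$ in general.

*2) Computation.* We show that the bound $\Omega(\sqrt N\,T)$ holds in every dimension $p\ge12$, with no logarithmic loss.

*3) Analysis.* We construct a random valley in fixed dimension that alternates between wide rooms and narrow corridors on $O(\log\log T)$ scales. We then distribute it over the nodes with a fixed number of auxiliary coordinates, shared by all scales. The factor $p$ follows by taking independent copies, which is possible because each copy has fixed dimension.

Several ingredients are borrowed. Hiding a random path and resampling its tail come from local search [17], [18]. Lemma 6 adapts the lifting of the classical adversary bound by Anshu, Ben-David and Kundu [21], with the gadget of [20] and the method of [19]. Lemma 5 is a form of the distributed data processing inequality of [22]. Spreading a signal over $N$ components with bias $N^{-1/2}$ is the idea of [8]. Auxiliary coordinates that carry the players' inputs appear in [23].

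### C. Outline of the paper and notation

Section II states the models and results, Section III proves them, and Section IV concludes. The norm $\|\cdot\|$ is Euclidean, and $a_+=\max\{a,0\}$. The letters $c,C$ denote positive universal constants that may change from line to line. We write $I$ for mutual information in nats, $h$ for Hellinger distance, and $\mathrm{TV}$ for total variation distance.

## II. The computation models and main results

**Assumption 1.** Each $f_{i,j}$ has an $L$-Lipschitz gradient, and $F(0)-\inf F\le\Delta$.

**Assumption 2.** $\|\nabla f_i(0)\|^2\le2\sqrt n\,L\Delta$ for every $i$.

Assumption 2 limits the initial heterogeneity and is needed only for the upper bound in Theorem 1. An algorithm *solves* (1) if, on every admissible instance, it returns an $\epsilon$-accurate point with probability at least $2/3$.

### A. Communication complexity

In a *protocol*, node $i$ knows $f_i$ and may perform any computation. The nodes share random coins and write bits on a board that all can read. The board and the coins determine who writes next. At the end, a designated node outputs a point. This model contains message passing over any graph, provided that the schedule is determined by the coins and the earlier messages.

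Let $\mathsf B$ be the least worst-case number of bits of a protocol that solves (1) under Assumptions 1 and 2.

For $\|v\|\le R$, let $Q_R(v)$ round each coordinate of $v$, independently and without bias, to a neighboring multiple of $R/(4\sqrt p)$; set $Q_0=0$. The following method combines recursive gradient estimates [3]–[5] with this standard rounding [6].

**Algorithm 1.** Set $b=\lceil\sqrt n\rceil$, $\alpha=1/(4L)$, $x^0=0$, $g_i=0$ and $R^2=2\sqrt nL\Delta$. Repeat the following epoch $\lceil120T/b\rceil$ times.

1. Each node writes $Q_R(\nabla f_i(x^0)-g_i)$, which is added to $g_i$. Set $v^0=\frac1n\sum_ig_i$.
2. For $t=0,\dots,b-1$, set $x^{t+1}=x^t-\alpha v^t$ and sample $b$ nodes uniformly with replacement. Each writes $Q_{L\|x^{t+1}-x^t\|}(\nabla f_i(x^{t+1})-\nabla f_i(x^t))$. Add the average of these vectors to $v^t$ to get $v^{t+1}$.
3. Set $R\leftarrow R/4+L\|x^b-x^0\|$ and then $x^0\leftarrow x^b$.

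Output $x^t$ for a uniformly random epoch and a uniformly random $t<b$.

**Theorem 1.** *For all $n\ge2$, $m\ge1$, $p\ge100$ and $T\ge C\sqrt n$,*
$$
c\,pT\max\Big\{1,\sqrt{n/\log T}\Big\}\le\mathsf B\le C\,pT\sqrt n .
$$
*Algorithm 1 attains the upper bound. The lower bound holds even if all the gradients $\nabla f_i(0)$ are equal.*

**Remark 1 (Two nodes).** For $n=2$ the complexity is $\Theta(pL\Delta/\epsilon)$ bits in every dimension $p\ge100$. Thus the polylogarithmic protocols for convex costs [11] have no non-convex counterpart. Local training, higher derivatives and compression cannot improve on a constant number of bits per coordinate per gradient step.

**Remark 2 (Networks with a bottleneck).** Suppose that the nodes split into two parts, of at least $n/3$ nodes each, joined by edges that carry $b_0$ bits per round in total. Give each part suitably scaled copies of one cost of a two-node instance. The case $n=2$ then shows that every decentralized method needs $\Omega(pT/b_0)$ rounds.

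### B. Component gradient complexity

In the oracle model, a call selects a component and a point, and returns the value and gradient of that component there. Calls may depend arbitrarily on earlier replies and on random coins. Communication is free.

**Theorem 2.** *For all $N\ge1$, $p\ge12$ and $T\ge C\sqrt N$, every algorithm that solves (1) under Assumption 1 makes at least $c\sqrt N\,T$ calls in the worst case.*

**Remark 3 (Optimality of variance reduction).** The bound matches [3], [4]. It implies $\Omega(\sqrt{m/n}\,T)$ gradients at the busiest node. GT-SARAH attains this rate in the big-data regime [2], whereas the guarantee for GT-SAGA is $O(m^{2/3}n^{-1/3}T)$ [1].

**Remark 4 (A single function).** For $N=1$, gradient descent is optimal on $\mathbb R^{12}$ among all randomized algorithms. This is consistent with [14], [15], because our instance extends over a distance of order $\Delta/\sqrt\epsilon$ and does not fit in a unit cube.

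## III. Complexity analysis

Subsections B–D construct the hard function, and Subsection E distributes it over the nodes. Subsection F bounds what a protocol can learn about it.

### A. Preliminaries

We use $\mathrm{TV}\le\sqrt2\,h$, $h^2\le\mathrm{KL}$, and the joint convexity of $h^2$. For independent $V_1,\dots,V_k$ and any $\Pi$,
$$
\sum_iI(V_i;\Pi)\le I(V;\Pi)\le\sum_iI(V_i;\Pi\mid V_{-i}),
$$
and conditioning on some of the $V_i$ can only increase the information that $\Pi$ has about the others.

Suppose that two sides with inputs $X,Y$ and independent private coins run a protocol, and let $\nu(X,Y)$ be the law of the transcript. The cut-and-paste identity [19] states that
$$
h\big(\nu(X,Y),\nu(X',Y')\big)=h\big(\nu(X',Y),\nu(X,Y')\big).\tag{2}
$$

Fix $q\in\{11,21\}$ and a large power of two $w_0$. Let $w_{j+1}$ and $U_j$ be the least powers of two that are at least $w_j^{6/5}$ and $w_j^{19/20}$ respectively. Put $D_j=w_j^{9/5}$. Since $(6/5)^3=1.728$,
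$$
w_{j+2}\le Cw_{j-1}^{-0.07}D_{j-1}.\tag{3}
$$
For each fixed $a>0$, the sum $\sum_jw_j^{-a}$ tends to zero as $w_0\to\infty$. Constants in the geometric estimates do not depend on $w_0$. We take $w_0$ large enough for these estimates and then regard it as a universal constant.

### B. A random valley in fixed dimension

Write points as $v=(t,y)\in\mathbb R\times\mathbb R^q$, and call $t$ time. Let $\psi(s)=(1-s^2)_+^3$. A *tube* of depth $d$, center $\gamma$ and radius $r$ is the function $d\,\psi(\|y-\gamma\|/r)$.

We define recursively a *run of level $j$*. It is a random function $G(t,y)$ on $[0,\tau_j]\times\mathbb R^q$, with $t$ measured from the start of the run and $y$ from its origin. Its *standard tube* has radius $w_j$ and depth $d(t)=D_j+2t$. The run begins with a standard tube centered at its origin.

Time is divided into *slots*. Within a slot, a center, radius or weight changes only in the middle half, along a fixed smooth monotone ramp. Two kinds of level-$j$ slot contain just a standard tube.

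- A *wait* lasts $10w_{j+1}$, and the center is fixed.
- A *step* lasts $10w_j$, and the center stays or moves by $\pm8w_j$ along one axis.

A *journey* draws a fresh *destination* uniformly from
$$
\Lambda_j=\{o\in8w_{j+1}\mathbb Z^q:\ \|o\|_\infty\le w_{j+2}/(4q)\}.
$$
It then spends $w_{j+2}/w_j$ steps on each axis in turn, moving that coordinate of the center toward the destination until it agrees. A journey lasts $O(w_{j+2})$.

A run of level $0$ is a wait, a journey and a wait, with the last wait lengthened so that $\tau_0=D_0$. A run of level $j\ge1$ is a wait, then $k_j=\lfloor D_j/(2\tau_{j-1})\rfloor$ *blocks*, then a wait. The *exit* of a run is its last destination.

A block has the four parts below. Let $o$ be the center when the block begins, and let $t_0$ be the time at which part 2 begins. Put
$$
e(t)=D_{j-1}+2(t-t_0),\qquad H=d(t)-e(t),\qquad\Psi_\varrho(y)=\psi\big((\|y-o\|-\varrho)_+/w_j\big).
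$$
The number $H$ does not depend on $t$.

1. *Opening*, a slot of length $10w_{j+1}$. As $\varrho$ goes from $0$ to $w_{j+1}$ and $r$ from $w_j$ to $w_{j-1}$,
$$G=H\Psi_{\varrho(t)}+e(t)\psi(\|y-o\|/r(t)).$$
2. *Child.* Here $G$ is $H\Psi_{w_{j+1}}$ plus an independent run of level $j-1$ with origin $o$. Let $o'$ be the position of its exit.
3. *Closing*, a slot of length $10w_{j+1}$. As $\eta$ goes from $0$ to $1$ and $r$ from $w_{j-1}$ to $w_j$,
$$G=(1-\eta(t))H\Psi_{w_{j+1}}+\eta(t)H\psi(\|y-o'\|/w_j)+e(t)\psi(\|y-o'\|/r(t)).$$
4. *Journey* from $o'$ to a fresh destination.

Thus the valley widens into a flat room, a thinner valley wanders inside the room, and a narrow corridor leaves from wherever the thinner valley ends. The formulas agree near slot boundaries.

By induction and (3),
$$
\tau_j=k_j\tau_{j-1}\big(1+O(w_{j-1}^{-0.07})\big)\in[D_j/3,D_j].\tag{4}
$$
Hence $e\asymp D_{j-1}$ in parts 1–3, $H\asymp D_j$, and $0\le G\le d$. In level-$j$ slots, centers lie on $8w_j\mathbb Z^q$ at slot boundaries. A child is supported within distance $w_{j+1}/2$ of $o$, so it lies in the flat part of its room. The tubes of the closing slot also lie there.

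Given a large $\tau$, choose the top level $J\ge1$, and reduce its number of blocks if necessary, so that $\tau/4\le\tau_J\le\tau$. Call the level-0 runs *leaves*, and let $K$ be their number. Multiplying (4) over the levels gives $K\ge c\tau$. Also $w_{J+2}\le\tau$ by (3).

Extend the first and last waits of the top run to all $t\in\mathbb R$, with depth $d(t)=D_J+2\sigma(t)$. Here $\sigma(t)=t$ on $[0,\tau_J]$, $\sigma$ is constant on each side of $[-w_J,\tau_J+w_J]$, $0\le\sigma'\le1$, and $|\sigma''|\le C/w_J$. Put $\beta(t)=t$ for $t\ge0$ and $\beta(t)=2\sigma(t)-t$ for $t\le0$. Let $A$ denote the outcome of all random choices, let $u(A)$ be the top exit, and define
$$
F_A(t,y)=\beta(t)-G(t,y)+2c_0\sqrt{1+\|y\|^2}.
$$

**Lemma 1.** *For a small universal $c_0$, we have $F_A(0)-\inf F_A\le C\tau$, and $\|\nabla F_A(t,y)\|\le c_0$ implies $\|y-u(A)\|<w_J$.*

*Proof.* The gap bound follows from $G\le d$ and $G(0)=D_J$.

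Suppose that $\|\nabla F_A\|\le c_0$. Then $\|\nabla_yG\|\le3c_0$. We first let $t\in[0,\tau_J]$ lie in a level-$j$ slot, and show that $|1-\partial_tG|\ge1/2$, a contradiction.

The rooms of the enclosing higher-level blocks do not depend on $t$. If $y$ is not interior to the flat part of one of them, all lower-level terms vanish nearby and $\partial_tG=0$. Otherwise those rooms are locally constant and can be ignored. In a closing slot with $\|y-o'\|\ge w_j$, we have $\partial_tG=-\eta'H\Psi_{w_{j+1}}\le0$.

In all remaining cases, the terms that vary with $y$ are radially non-increasing about a common center. Each therefore has $y$-gradient of norm at most $3c_0$. Centers and radii move at bounded speed, so their motion contributes $O(c_0)$ to $\partial_tG$. Write the innermost tube as $e\psi(s)$ with $s=\|y-\gamma\|/r$; in waits and steps, $e=d$. Then
$$
\partial_tG=2\psi(s)-E+O(c_0),
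$$
where $E=\eta'H(1-\psi(\|y-o'\|/w_j))\ge0$ in a closing slot and $E=0$ otherwise.

Since $e/r\ge1$ and $e|\psi'(s)|/r\le3c_0$, either $\psi(s)\le0.1$ or $\psi(s)\ge0.9$. In the first case $\partial_tG\le1/2$. In the second case $s\le Cr/e$, so in a closing slot
$$
E\le C\frac{D_j}{w_{j+1}}\Big(\frac{w_j}{D_{j-1}}\Big)^2\le Cw_{j-1}^{-0.48}.
$$
Hence $\partial_tG\ge3/2$. This excludes $t\in[0,\tau_J]$.

For $t\le0$,
$$
F_A=-t-D_J+d(t)\big(1-\psi(\|y\|/w_J)\big)+2c_0\sqrt{1+\|y\|^2}.
$$
If $\|y\|\ge1$, the radial derivative exceeds $c_0$. If $\|y\|\le1$, then $\partial_tF_A\le-1/2$. Finally, for $t\ge\tau_J$ we have $\partial_tF_A=1$ outside the last tube. ∎

### C. Decomposition into cells

We next write $F_A$ in a dictionary that does not depend on $A$. The schedule of slots, and all depths, are deterministic.

The *room piece* of a level-$j$ block is $\zeta(t)H\Psi_{\varrho(t)}$. The weight $\zeta$ rises smoothly from $0$ to $1$ in the second tenth of the opening slot, equals $1$ until the closing slot, equals $1-\eta$ there, and then vanishes. This piece is determined by the block and by $o$.

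Subtract all room pieces from $G$. Near a slot boundary, what remains is a motionless standard tube of level $j'$, the smaller of the two adjacent levels. Cut the remainder by a smooth partition of unity in $t$ that switches within distance $w_{j'}$ of each boundary. This gives one *tube piece* per slot. It is determined by the slot, the center at the start of the slot, and the move, which is $0$, $+$ or $-$.

The first tube piece of the top run is deterministic. We absorb it, together with $\beta$ and the square root, into a function $F_0$ with $C$-Lipschitz gradient. Every other piece that can occur is called a *cell* $\omega$, with function $P_\omega$ and level $j=j(\omega)$. We identify $A$ with the set of cells that occur in it.

**Lemma 2.** *We have $F_A=F_0-\sum_{\omega\in A}P_\omega$, and there are at most $C\tau^{q+1}$ cells. There exist smooth envelopes $\chi_\omega$ with values in $[0,1]$, and a coloring of the cells with $19$ colors, such that:*

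*(a) $|P_\omega|\le CD_j$, $\|\nabla P_\omega\|\le CD_j/w_j$, and $\nabla P_\omega$ is $Cw_j^{-1/6}$-Lipschitz;*

*(b) $\chi_\omega=1$ on the support of $P_\omega$, $\|\nabla\chi_\omega\|\le C/w_j$, $\|\nabla^2\chi_\omega\|\le C/w_j^2$, and $\chi_\omega$ vanishes near the origin;*

*(c) if two envelopes of one color have intersecting supports, their levels differ, and the higher one equals $1$ near the support of the lower one.*

*Proof.* There are at most $\tau$ slots, and at most $C\tau^q$ possible centers in each. This gives the count.

Each term of a level-$j$ piece is a depth of order $D_i$ times a profile that varies on scales at least $cw_i$ in $t$ and $y$, where $i\in\{j-1,j\}$. Here we use that $(\|y\|-\varrho)_+^2$ has a Lipschitz gradient in $(y,\varrho)$ for $\varrho\ge0$. Since $D_i/w_i^2\le Cw_j^{-1/6}$, (a) follows.

For a tube cell, take the smallest box containing the slot and the segment traveled by the center. Let $\chi_\omega$ equal $1$ within sup-distance $w_j$ of this box, and vanish beyond $2w_j$. For a room cell, let $\chi_\omega$ equal $1$ from opening through closing on $\|y-o\|_\infty\le2w_{j+1}$. Let it vanish beyond a time margin of $2w_j$, and for $\|y-o\|_\infty\ge3w_{j+1}$. This gives (b).

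Color a tube cell by its slot number modulo $3$, its move, and the parity of its starting lattice coordinate along the axis of the slot. For a slot that is not a step, use the first axis. This takes $18$ colors. Cells of one color in the same slot have disjoint envelopes, because the lattice spacing is $8w_j$. Every neighbor of a level-$j$ slot lasts at least $10w_j$, since runs begin and end with waits. So envelopes from slots at least three apart are disjoint too.

Give all rooms the last color. Rooms of one level are separated in time or have centers at least $8w_{j+1}$ apart. A lower-level room whose envelope overlaps a level-$j$ room's envelope in time belongs to the child of that block. It therefore lies in the flat part of one possible room of the block and far from the others. This proves (c). ∎

In particular, each point lies in the envelope supports of at most $19$ cells per level.

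### D. Resampling the tail

Given $A$, choose a leaf uniformly. Redraw every destination whose journey lies in that leaf or later, and call the result $A'$. The pair $(A,A')$ is exchangeable. The top exit is always redrawn, so $\Pr[u(A)=u(A')]\le0.01$.

**Lemma 3.** *For every $A$ and every cell $\omega$ of level $j$,*
$$
\Pr[\omega\in A'\setminus A\mid A]\le Cw_j^{(10-q)/5}/K .
$$

*Proof.* Attach each room cell to its opening slot. Fix the chosen leaf. If the slot of $\omega$ precedes this leaf, then $\omega\notin A'\setminus A$. Otherwise let $i\ge j$ be the level of the smallest run containing both the leaf and the slot. We claim that
$$
\Pr[\omega\in A'\mid A,\text{leaf}]\le Cw_i^{-(q-1)/5}.\tag{5}
$$
For $i=0$ this holds by the choice of $C$. For $i\ge1$, the event $\omega\in A'$ prescribes the center at the start of the slot. There are three cases.

- The slot is a closing slot of the level-$i$ run. Its center has the redrawn exit of a child as an independent summand. This exit is uniform on $\Lambda_{i-1}$.
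- The slot is a step of a journey of the level-$i$ run. Apart from the moving coordinate, each coordinate of the center agrees with the start of the journey or with its destination. The start has a redrawn child's exit as a summand, and the destination is redrawn.
- Otherwise, the slot lies in a later block or in the last wait. Its center has a redrawn destination from $\Lambda_i$ as an independent summand.

Both $\Lambda_{i-1}$ and $\Lambda_i$ are product sets with at least $cw_i^{1/5}$ values per coordinate. This proves (5).

The level-$i$ run containing the slot has at most $D_i$ leaves. Averaging (5) over the leaf therefore gives at most $\frac CK\sum_{i\ge j}w_i^{9/5-(q-1)/5}$. ∎

### E. Distributing the valley over the nodes

Encode a bit $Z_\omega$ by an even residue $X_\omega$ and an odd residue $Y_\omega$ modulo $8$. Choose the pair uniformly subject to
$$
X_\omega-Y_\omega\in\{\pm1\}\ \text{ if }Z_\omega=1,\qquad X_\omega-Y_\omega\in\{\pm3\}\ \text{ if }Z_\omega=0,
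$$
independently over cells. Write each residue as two signs, and let $\xi_\omega\in\{\pm1\}^4$ collect the four signs.

Fix a smooth $g:\mathbb R^4\to[0,1]$, with period $4$ in each coordinate, that equals the encoded bit within distance $1/2$ of each point of $\{\pm1\}^4$. Fix a smooth $s:\mathbb R\to\mathbb R$ of period $1$ with $s(a)=a$ for $|a|\le1/4$. Let $s_j(z)=w_js(z/w_j)$, applied coordinatewise.

Introduce $z\in\mathbb R^{76}$, with four coordinates per color, and let $z_\omega$ be the block of the color of $\omega$. Given approximations $\bar\xi_\omega\in\mathbb R^4$ to the $\xi_\omega$, define, with $j=j(\omega)$,
$$
\Phi(v,z)=F_0(v)+\tfrac12\|z\|^2+\sum_\omega\Big[2U_j^2\chi_\omega(v)^2-U_j\chi_\omega(v)\langle s_j(z_\omega),\bar\xi_\omega\rangle-P_\omega(v)g(z_\omega/U_j)\Big].\tag{6}
$$
The data enter (6) affinely. By Lemma 2, the gradient of the bracket is $Cw_j^{-1/20}(1+\|\bar\xi_\omega\|)$-Lipschitz. Summing over levels shows that $\nabla\Phi$ is Lipschitz with constant $C(1+\max_\omega\|\bar\xi_\omega\|)$.

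**Lemma 4.** *Let $Z$ be the indicator of $A$, and suppose that $\|\bar\xi_\omega-\xi_\omega\|\le1/w_{j(\omega)}$ for all $\omega$. Then $\Phi(0)-\inf\Phi\le C\tau$, and $\|\nabla\Phi(t,y,z)\|\le c_0/2$ implies $\|y-u(A)\|<w_J$.*

*Proof.* Let $\theta=\sum_jU_j/w_j$, which is as small as we wish. Take a point with $\|\nabla_z\Phi\|\le1$. Fix a color, and write $z$ for its block.

List the cells of this color whose envelope supports contain $v$ as $1,\dots,k$, with levels $j_1>\dots>j_k$. By Lemma 2(c), $\chi_l=1$ near $v$ for $l<k$. Put $b_l=\sum_{i\le l}U_{j_i}\chi_i(v)\xi_i$ and $b_0=0$. We prove by induction on $l$ that, near the given point,
$$
s_{j_l}(z)=z-b_{l-1},\qquad P_l(v)\,g(z/U_{j_l})=Z_lP_l(v).\tag{7}
$$

The $z$-gradient of the $i$-th bracket in (6) is $O(U_{j_i})$. Its last term contributes only $O(D_{j_i}/U_{j_i})$. If (7) holds for all smaller indices, the bound on $\nabla_z\Phi$ gives
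$$
\|z-b_{l-1}\|\le1+\theta+CU_{j_l}\le w_{j_l}/5 .
$$
The coordinates of $b_{l-1}$ are multiples of both $w_{j_l}$ and $4U_{j_l}$. This proves the first identity in (7). Using it in $\nabla_z\Phi$, we get
$$
\|z-b_l\|\le1+\theta+CD_{j_l}/U_{j_l}+C\sum_{i>l}U_{j_i}\le U_{j_l}/4 .
$$
If $\chi_l(v)=1$, then $z/U_{j_l}$ is within $1/4$ of $\xi_l$ modulo $4$, and the second identity follows. If $\chi_l(v)<1$, then $P_l$ vanishes near $v$. This completes the induction.

Since $\|\xi_l\|^2=4$, the squares in (6) now telescope. Near the given point,
$$
\Phi=F_A(v)+\sum_{\text{colors}}\Big[\tfrac12\|z-b_k\|^2-\sum_{l\le k}U_{j_l}\chi_l(v)\langle z-b_{l-1},\bar\xi_l-\xi_l\rangle\Big].
$$
In particular $\|z-b_k\|\le1+\theta$. Only $\chi_k$ varies with $v$, and $\|z-b_{l-1}\|\le CU_{j_l}$. Hence
$$
\|\nabla_v\Phi-\nabla F_A\|\le C\theta\le c_0/2,\qquad|\Phi-F_A|\le Cw_J\le C\tau .
$$

The first estimate and Lemma 1 give the claim about small gradients. For each $v$, the function $\Phi(v,\cdot)$ is coercive, so the second estimate applies at its minimizer. Together with $\Phi(0)=F_A(0)$, this gives the gap bound. ∎

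Now choose four disjoint groups of nodes. Groups 1 and 2 have at least $n/5$ nodes each. Groups 3 and 4 have $\lfloor n/4\rfloor$ nodes each. For a large constant $C_1$, put
$$
\delta=\min\{1,\sqrt{(\log T)/n}\},\qquad\delta_j=C_1w_j\sqrt{(\log T)/n}.
$$
Call a level-$j$ cell *noisy* if $\delta_j\le1/100$, and *exact* otherwise. There are no noisy cells when $n<4$.

- For an exact cell, all nodes of group 1 receive $X_\omega$, and all nodes of group 2 receive $Y_\omega$. We set $\bar\xi_\omega=\xi_\omega$.
- For a noisy cell, each node of group 3 receives the two signs of $X_\omega$, each multiplied by an independent random sign of mean $\delta_j$. Group 4 receives $Y_\omega$ in the same way. We let $\bar\xi_\omega$ be the group averages divided by $\delta_j$.

In both cases $\bar\xi_\omega$ is an average over all $n$ nodes of vectors $\bar\xi_{i,\omega}$, where $\bar\xi_{i,\omega}$ is known to node $i$ and has norm at most $C/\delta$. Let $f_i$ be (6) with $\bar\xi_{i,\omega}$ in place of $\bar\xi_\omega$. Then $\frac1n\sum_if_i=\Phi$, each $f_i$ is $(C/\delta)$-smooth, and all $f_i$ agree near the origin.

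Assume that $\tau\le T$. By Hoeffding's inequality and the cell count, the hypothesis of Lemma 4 fails with probability at most $T^{-C_2}$, where $C_2$ can be made arbitrarily large through $C_1$. For any noise, (6) gives
$$
\Phi(0)-\inf\Phi\le C\tau^2\Big(1+\sum_\omega\|\bar\xi_\omega-\xi_\omega\|\Big).
$$
Each summand has second moment at most $1$. By Cauchy–Schwarz, the failure event contributes at most $1$ to the expected gap. Thus
$$
\mathbb E[\Phi(0)-\inf\Phi]\le C\tau .\tag{8}
$$

### F. Bounds on the information in a transcript

**Lemma 5.** *Let $V$ be a uniform bit. Suppose that the players' inputs $a_i$ are independent given $V$, and that the two conditional laws of each $a_i$ have likelihood ratio in $[e^{-\kappa},e^\kappa]$, with $\kappa\le1/20$. Then the transcript of any private-coin protocol satisfies*
$$I(V;\Pi)\le20\kappa^2I(a;\Pi\mid V).$$

*Proof.* Let player $i$ write the bit $W$ after the prefix $\pi$, and condition on $\pi$. This conditioning multiplies the law of $a_i$ given $V=v$ by a function of $a_i$ that does not depend on $v$, and then renormalizes. Hence $\Pr(a_i\mid v)/\Pr(a_i)=1+e_v(a_i)$ with $|e_v|\le e^{2\kappa}-1\le3\kappa$. Also, $V\to a_i\to W$ is a Markov chain.

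Bounding KL by $\chi^2$, and then using $\mathbb E e_v(a_i)=0$ and Pinsker's inequality,
$$
I(V;W)\le\tfrac12\sum_v\,2\Pr(V=v)\,\mathbb E\big(\mathbb E[e_v(a_i)\mid W]\big)^2\le18\kappa^2I(a_i;W).
$$
Since $I(a_i;W)=I(V;W)+I(a_i;W\mid V)$, we get $I(V;W)\le20\kappa^2I(a;W\mid V)$. Sum over the bits of the transcript. ∎

In the next lemma, the cells may come from several copies of the construction, and $Z$ is an arbitrary bit string indexed by them. Put $\lambda_\omega=\delta_{j(\omega)}^2$ for noisy cells and $\lambda_\omega=1$ for exact cells. In both cases,
$$
\lambda_\omega\le Cw_{j(\omega)}^2\delta^2 .\tag{9}
$$

**Lemma 6.** *Fix a deterministic $B$-bit protocol. Let $\Pi_Z$ be the law of its transcript when the inputs encode $Z$. Let $S$ be a random set of cells with $\lambda_\omega\Pr[\omega\in S]\le\gamma$ for all $\omega$. Write $Z\oplus S$ for $Z$ with the bits in $S$ flipped. Then*
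$$\mathbb E_S\,h^2(\Pi_Z,\Pi_{Z\oplus S})\le C\gamma B.$$

*Proof.* Generate the inputs from $Z$. For each cell, a fair coin selects $X_\omega$ or $Y_\omega$ to be revealed. Let $\mathsf R$ record these coins and the revealed values. Given $\mathsf R$, each unrevealed residue is determined by a uniform bit $V_\omega$, and these bits are independent.

*Step 1: $\mathbb E_SI(V_S;\Pi\mid\mathsf R)\le C\gamma B$.* Let $\mathcal N$ be the set of noisy cells, and order the exact cells. For fixed $S$, independence gives
$$
I(V_S;\Pi\mid\mathsf R)\le\sum_{\omega\in S\cap\mathcal N}I(V_\omega;\Pi\mid\mathsf R,V_{\mathcal N\setminus\omega})+\sum_{\omega\in S\setminus\mathcal N}I(V_\omega;\Pi\mid\mathsf R,V_{\mathcal N},V_{<\omega}),
$$
where $V_{<\omega}$ collects the earlier exact cells. Summed over all exact cells, the terms of the second kind total at most $B$.

For the first kind, regard each of groups 1 and 2 as a single player. Given $\mathsf R$ and $V_{\mathcal N}$, all players' inputs are independent. Let $a_\omega$ be the noisy signs received at $\omega$, and treat all other inputs as private coins. Lemma 5 with $\kappa=5\delta_j$ bounds the term by $C\lambda_\omega I(a_\omega;\Pi\mid\mathsf R,V_{\mathcal N})$. The $a_\omega$ are conditionally independent, so these informations also total at most $B$. Averaging over $S$ proves Step 1.

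*Step 2: $h^2(\Pi_Z,\Pi_{Z\oplus S})\le CI(V_S;\Pi\mid\mathsf R)$ for fixed $S$.* Write $X,Y$ for the residues on $S$. Let $\nu(X,Y)$ be the law of the transcript given these residues and the part of $\mathsf R$ outside $S$. Under this conditioning, the remaining inputs of groups 1 and 3 are independent of those of groups 2 and 4. So (2) applies.

Put $X'=2Y-X$ and $Y'=2X-Y$ modulo $8$. The pairs $(X',Y)$ and $(X,Y')$ encode the same bits as $(X,Y)$. The map $(X,Y)\mapsto(X',Y')$ is invertible and $X'-Y'=3(Y-X)$, so $(X',Y')$ is a uniform encoding of the flipped bits. By convexity, (2) and the triangle inequality,
$$
h^2(\Pi_Z,\Pi_{Z\oplus S})\le2\,\mathbb Eh^2\big(\nu(X',Y),\nu(X,Y)\big)+2\,\mathbb Eh^2\big(\nu(X,Y),\nu(X,Y')\big).
$$

We bound the first term; the second is symmetric. Let $U\subseteq S$ be the set of cells at which $Y$ is revealed. Let $X^U$ equal $X'$ on $U$ and $X$ elsewhere. The set $U$ is uniform and independent of $(X,Y)$. So the moves $(X,Y)\to(X^U,Y)$ and $(X^U,Y)\to(X',Y)$ have the same law, and
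$$
\mathbb Eh^2\big(\nu(X,Y),\nu(X',Y)\big)\le4\,\mathbb Eh^2\big(\nu(X,Y),\nu(X^U,Y)\big).
$$
Given $\mathsf R$, the pairs $(X,Y)$ and $(X^U,Y)$ have the same law. Compare each of the two transcript laws with the law of $\Pi$ given $\mathsf R$, and use $h^2\le\mathrm{KL}$. The right-hand side is then at most $16I(V_S;\Pi\mid\mathsf R)$. ∎

### G. Proof of Theorem 1

*Lower bound.* Take $q=21$, so that $\Phi$ has $1+21+76=98$ variables. Let $M=\lfloor p/98\rfloor$. Give each node the sum of its functions from $M$ independent copies, placed on disjoint coordinates. Unused coordinates are ignored, and all $m$ components of a node are equal.

The node functions are $(C/\delta)$-smooth. By (8) and Markov's inequality, the gap is at most $CM\tau$ with probability at least $0.99$. If the squared gradient norm is at most $c_0^2M/400$, then at least $99\%$ of the copies have gradient norm at most $c_0/2$.

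Rescale the values and the variables so that the smoothness bound becomes $L$ and this threshold becomes $\epsilon$. The gap bound becomes $C\epsilon\tau/(\delta L)$. It is at most $\Delta$ for $\tau=c\delta T$, and this $\tau$ is large because $T\ge C\sqrt n$. Assumption 2 then holds, since $\nabla f_i(0)=\nabla F(0)$ and $\|\nabla F(0)\|^2\le2L\Delta$.

Consider a protocol that solves (1) with $B_0$ bits, and cut it off after $B_0$ bits on all other inputs. In each copy, the output node rounds the $y$-part of its output to the nearest point of $\Lambda_J$ and writes this guess. The total length is $B\le B_0+CM\log\tau$. By Lemma 4, the guess in a uniformly random copy equals its exit with probability at least $0.6$. Fix the coins so that this remains true.

Let $Z$ be the indicator of the cells that occur in the $M$ copies. Obtain $Z'$ by choosing a uniform copy and replacing its $A$ by $A'$. The pair $(Z,Z')$ is exchangeable. When the two exits differ, no transcript guesses both correctly. Therefore
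$$
1.2\le1+\mathbb E\,\mathrm{TV}(\Pi_Z,\Pi_{Z'})+0.01 .\tag{10}
$$

We compare both strings with their coordinatewise maximum $Z\vee Z'$. This string need not describe a valley, but Lemma 6 does not require that. Given $Z$, it differs from $Z$ on $S=A'\setminus A$ in the chosen copy. By Lemma 3 and (9),
$$
\lambda_\omega\Pr[\omega\in S\mid Z]\le C\delta^2w_j^{2-11/5}/(MK)\le C\delta^2/(MK).
$$
Lemma 6, exchangeability and the triangle inequality give
$$
\mathbb E\,\mathrm{TV}(\Pi_Z,\Pi_{Z'})\le2\,\mathbb E\,\mathrm{TV}(\Pi_Z,\Pi_{Z\vee Z'})\le C\sqrt{\delta^2B/(MK)} .
$$
With (10), this yields $B\ge cMK/\delta^2\ge cM\tau/\delta^2$. For large $\tau$ the appended guesses are negligible. Hence $B_0\ge cpT/\delta$, as claimed.

*Upper bound.* We have $\|Q_R(v)-v\|\le R/4$. The vector $Q_R(v)$ is specified by an integer point in a ball of radius $5\sqrt p$, which takes $O(p)$ bits. Steps 1 and 3 of Algorithm 1 preserve the invariant $\|\nabla f_i(x^0)-g_i\|\le R$ at the start of each epoch. An epoch costs $O((n+b^2)p)=O(np)$ bits, so the total is $O(pT\sqrt n)$.

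Condition on the start of an epoch. Put $e_t=v^t-\nabla F(x^t)$ and $W=\sum_{t<b}\mathbb E\|v^t\|^2$. The initial rounding errors are independent and centered, so $\mathbb E\|e_0\|^2\le R^2/(16n)$. Each increment $e_{t+1}-e_t$ is conditionally centered, with second moment at most $\|v^t\|^2/(8b)$. Since $b^2\le4n$, and by the update in step 3,
$$
\sum_{t<b}\mathbb E\|e_t\|^2\le\frac{R^2}{4b}+\frac W8,\qquad\mathbb ER_{\rm new}^2\le\frac{R^2}8+\frac{bW}8 .
$$
Smoothness gives
$$
F(x^{t+1})\le F(x^t)-\tfrac\alpha2\|\nabla F(x^t)\|^2-\tfrac{3\alpha}8\|v^t\|^2+\tfrac\alpha2\|e_t\|^2 .
$$
So in each epoch the nonnegative quantity $F(x^0)-\inf F+\alpha R^2/b$ decreases in expectation by at least $\frac\alpha2\sum_{t<b}\mathbb E\|\nabla F(x^t)\|^2$. It starts at no more than $3\Delta/2$. The output $\hat x$ therefore satisfies $\mathbb E\|\nabla F(\hat x)\|^2\le\epsilon/10$, and Markov's inequality completes the proof. ∎

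### H. Proof of Theorem 2

Take $q=11$, so that $F_A$ has $12$ variables. For $N\ge144$, choose $\delta\in[N^{-1/2},3N^{-1/2}]$ such that $N(1+\delta)/2$ is an integer. For $N<144$, put $\delta=1$.

Given a bit string $Z$, draw independently for each cell a uniform sign column $(a_{l,\omega})_{l\le N}$ whose average is exactly $\delta(2Z_\omega-1)$. Define the $l$-th component as
$$
F_0-\sum_\omega\tfrac12\big(1+a_{l,\omega}/\delta\big)P_\omega .
$$
Each component is $(C/\delta)$-smooth. When $Z$ is the indicator of $A$, the components average to $F_A$. Rescaling as before, with accuracy threshold $c_0^2$, we may take $\tau=c\delta T$. By Lemma 1, an $\epsilon$-accurate point identifies $u(A)$. Fix the algorithm's coins and let it make $Q$ calls. Then (10) holds for the laws of its replies.

A reply is determined by at most $19$ column entries per level. Regard the algorithm as reading these entries one at a time. Let $S=A'\setminus A$, and let $\mathcal R$ be the number of distinct entries that it reads in columns of $S$ when the input is $Z$. Given $A$, this execution is independent of $S$. So Lemma 3 gives
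$$
\mathbb E\mathcal R\le\frac{CQ}K\sum_jw_j^{-1/5}\le\frac{CQ}K .
$$

Let $N\ge144$, and fix $A$ and $S$. Stop the execution before it reads more than $N/4$ entries in columns of $S$. Until then, the next such entry equals $+1$ with a probability in $[1/8,7/8]$, under both $Z$ and $Z\vee Z'$. The two probabilities differ by at most $4\delta/3$. Entries of other columns have the same conditional law under both inputs.

By the chain rule, the stopped executions have KL divergence at most $C\delta^2\,\mathbb E[\mathcal R\mid A,S]$. Pinsker's and Markov's inequalities, averaged over $A$ and $S$, give
$$
\mathbb E\,\mathrm{TV}(\Pi_Z,\Pi_{Z\vee Z'})\le\frac{4\,\mathbb E\mathcal R}N+C\sqrt{\frac{\mathbb E\mathcal R}N}.
$$
For $N<144$, the left-hand side is at most $\Pr[\mathcal R\ge1]\le\mathbb E\mathcal R$.

In both cases, exchangeability and (10) force $\mathbb E\mathcal R\ge cN$. Hence $Q\ge cNK\ge c\sqrt N\,T$. ∎

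## IV. Conclusion

The $1/\epsilon$ rate of decentralized non-convex methods cannot be improved by working in a fixed dimension, by computing more locally, or by designing better messages. Quantized recursive variance reduction is optimal in bits, up to a factor $\sqrt{\log T}$, in every dimension from $100$ on. The centralized recursive methods [3], [4] are optimal in component gradients in every dimension from $12$ on.

Three questions remain open here. The factor $\sqrt{\log T}$ for growing $n$ comes from a union bound over the noisy cells, and we do not know how to remove it. We have not optimized the dimensions, and the exact oracle complexity for $3\le p\le11$ is not determined. Finally, our round bound accounts for cut capacity but not for the spectral gap of the network.
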